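\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\numberwithin{equation}{para}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{A Polynomial Diameter Bound for Negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed $n$-manifold with sectional curvature in $[-1,0)$ has diameter at least $c/(n^{9/4}\log n)$, for an absolute constant $c>0$. The bound given by the Margulis Lemma is exponentially small in $n$. We also show that closed geodesics shorter than $c/(n^{9/4}\log n)$ cannot cluster.
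\end{abstract}

\maketitle

\section{Introduction}

Call a complete, connected Riemannian $n$-manifold $M$ {\it negatively curved} if its sectional curvature satisfies $-1\le K<0$. No negative upper bound for $K$ is required. Such a manifold has the form $X/\Gamma$, where $X$ is simply connected and $\Gamma\cong\pi_1(M)$ is a group of isometries acting freely and properly discontinuously. The distance on $X$ will be written $d$.

\begin{definition}
A number $\mu>0$ is a {\it Margulis number} for a closed negatively curved manifold $M=X/\Gamma$ if any two elements of $\Gamma$ which move a common point of $X$ by less than $\mu$ commute.
\end{definition}

The group $\Gamma$ is non-abelian, and is generated by the elements that move a given point by at most $2\diam M$. Hence $\diam M\ge\mu/2$ for every Margulis number $\mu$. The classical Margulis numbers decay exponentially with $n$, and so does the resulting bound for the diameter. The main result of this paper replaces that bound by a polynomial one. Set
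$$\epsilon_n=\frac{10^{-5}}{n^{9/4}\log n}.$$

\begin{theorem}\label{main}
Every closed negatively curved manifold $M$ of dimension $n\ge10^6$ has diameter at least $\epsilon_n/2$. Furthermore, $M$ contains at least $e^{\sqrt n/20}$ points whose mutual distances are at least $\epsilon_n/8$.
\end{theorem}

The classical bound takes care of the finitely many remaining dimensions, so that $\diam M\ge c/(n^{9/4}\log n)$ for all $n\ge2$, with $c>0$ absolute.

Theorem \ref{main} will be deduced in Section \ref{proof section} from a local statement, which does not require compactness. Closed geodesics are understood to be primitive, and are regarded as the same if they have the same image.

\begin{theorem}\label{local}
Let $M$ be a negatively curved manifold of dimension $n\ge10^6$, and let $c_1,\dots,c_k$ be distinct closed geodesics in $M$, each of length at most $\epsilon_n$. Then the closed $1$-neighborhood of $c_1\cup\dots\cup c_k$ contains at least $k\,e^{\sqrt n/20}$ points whose mutual distances are at least $1/(20000\,n)$.
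\end{theorem}

\begin{corollary}\label{count}
In a negatively curved manifold of dimension $n\ge10^6$, a ball of radius $1$ meets at most $(10^8n)^n$ closed geodesics of length at most $\epsilon_n$.
\end{corollary}

For comparison, a Margulis number $\mu\le1$ for a closed manifold keeps geodesics shorter than $\mu/2$ at distance at least $\mu/2$ from one another, so that at most $(C/\mu)^n$ of them meet a unit ball. With the classical value of $\mu$ this is a bound of the form $e^{Cn^2}$, and it applies only to exponentially short geodesics.

Here is some background. For orientable hyperbolic $3$-manifolds, Shalen \cite{shalen} proved that $0.29$ is a Margulis number with at most finitely many exceptions. In higher dimensions the basic problem is the dependence on $n$. Margulis and Heintze proved that closed negatively curved $n$-manifolds have a common Margulis number; see \cite{bgs}. Buser and Karcher \cite[\S2.5]{bk} made this explicit, and showed that every such manifold has a point of injectivity radius at least $4^{-(n+3)}$. For constant curvature, the estimates of Friedland and Hersonsky \cite{fh} and of Kellerhals \cite{kellerhals} are also exponentially small. Belolipetsky \cite[\S5]{bel} has suggested that the Margulis constant of hyperbolic $n$-space should have a polynomial lower bound, and records an example of M. Kapovich showing that it is $O(n^{-1/2})$.

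For closed hyperbolic manifolds of even dimension, the Gauss--Bonnet theorem bounds the diameter below independently of $n$. In variable curvature I know of no earlier bound that is better than exponential. The first assertion of Theorem \ref{main} is also the negatively curved case of Gromov's theorem on almost flat manifolds \cite{gromov}, with a pinching constant that is polynomial in the dimension.

These results fall short of a polynomial Margulis Lemma. They establish consequences that such a lemma would have in variable curvature, but they do not give a polynomial lower bound for a Margulis number, or for the radius of the largest embedded ball. I do not expect the exponent $9/4$ to be optimal.

The classical argument loses an exponential factor when it uses the pigeonhole principle to find a power of an isometry whose rotational part is close to the identity. The proof below never looks for such a power. Let $A\in O(n-1)$ be the holonomy of a short closed geodesic, represented by $\gamma\in\Gamma$. The tube in which $\gamma^j$ has small displacement has volume roughly proportional to $1/\det(I-A^j)$. Proposition \ref{powers} shows that, after a regularization, the average of this quantity over polynomially many $j$ is at least $e^{c\sqrt n}$, whatever $A$ may be. In negative curvature, different powers and different lifts of the geodesic give different elements of $\Gamma$. A volume count then shows that there is too little room for all these elements unless $M$ is large.

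The count by conjugacy classes is the one familiar from the geometric side of Selberg's trace formula \cite{selberg}. Averaging $\log\det(I-zA^j)$ against a Fej\'er kernel is an idea taken from the work of Blanksby and Montgomery \cite{bm} on algebraic integers near the unit circle. Proposition \ref{powers} is a relative of the one-sided power sum inequalities in \cite[Chapter 5]{montgomery}.

\section{Preliminaries}\label{prelim}

Throughout this section, $M=X/\Gamma$ is a negatively curved $n$-manifold and $m=n-1$.

Let $c$ be a closed geodesic in $M$, and let $L\subset X$ be a line that covers it. The stabilizer of $L$ in $\Gamma$ acts freely and properly discontinuously on $L$. It is therefore infinite cyclic, generated by an element $\gamma$ which translates $L$ by the length of $c$. I will say that the pair $(L,\gamma)$ {\it represents} $c$. Strict negativity of the curvature is used only in the following standard fact.

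\begin{proposition}\label{distinct}
Let $(L_1,\gamma_1),\dots,(L_k,\gamma_k)$ represent distinct closed geodesics. Then the elements $h^{-1}\gamma_a^jh$ are pairwise distinct, as $a$ ranges over $\{1,\dots,k\}$, $j$ over the non-zero integers, and $h$ over a set of representatives for $\langle\gamma_a\rangle\backslash\Gamma$.
\end{proposition}

\begin{proof}
Any two axes of an isometry are parallel, and distinct parallel lines bound a flat strip \cite[II.6.8 and II.2.13]{bh}. Since $K<0$, axes are unique. If $h^{-1}\gamma_a^jh=g^{-1}\gamma_b^ig$ with $i,j\ne0$, it follows that $h^{-1}L_a=g^{-1}L_b$. Hence $a=b$ and $gh^{-1}\in\langle\gamma_a\rangle$, and then $i=j$.
\end{proof}

Suppose that $(L,\gamma)$ represents a closed geodesic of length $\ell$. Parametrize $L$ by arc length so that $\gamma\cdot L(t)=L(t+\ell)$. Let $P_t$ be a parallel family of linear isometries from $\RR^m$ to the normal spaces of $L$. The normal exponential map
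$$E:\RR\times\RR^m\to X,\qquad E(t,v)=\exp_{L(t)}(P_tv),$$
is a diffeomorphism, and $d(E(t,v),L)=|v|$. There is a matrix $A\in O(m)$, the {\it holonomy}, such that
$$\gamma\cdot E(t,v)=E(t+\ell,Av).$$
We give $\RR\times\RR^m$ its Euclidean metric.

\begin{proposition}\label{normal}
If $|v|\le1$, then the Jacobian of $E$ at $(t,v)$ is at least $e^{-n|v|^2}$, and the point $y=E(t,v)$ satisfies
$$d(y,\gamma^jy)^2\le(1+2|v|^2)\bigl(j^2\ell^2+|A^jv-v|^2\bigr)$$
for every integer $j$.
\end{proposition}

\begin{proof}
Let $(a,w)\in\RR\times\RR^m$ be a unit vector. Its image under the differential of $E$ at $(t,v)$ is $Y(1)$, where $Y$ is the Jacobi field along $s\mapsto E(t,sv)$ with $Y(0)=aL'(t)$ and $Y'(0)=P_tw$. We work in a parallel frame. The two initial vectors are orthogonal, so $|Y(0)+sY'(0)|\le1$ for $0\le s\le1$, with equality for $s=1$. Since $|K|\le1$ we have $|Y''|\le|v|^2|Y|$, and therefore
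$$|Y(s)|\le1+|v|^2\int_0^s(s-u)|Y(u)|\,du.$$
Iterating this inequality gives $|Y(s)|\le\cosh(s|v|)$. Hence
$$|Y(1)-Y(0)-Y'(0)|\le\cosh|v|-1\le\tfrac35|v|^2.$$
Thus the singular values of the differential lie between $1-\frac35|v|^2$ and $1+\frac35|v|^2$. For $|v|\le1$ the first of these numbers is at least $e^{-|v|^2}$, which gives the bound for the Jacobian. The square of the second is at most $1+2|v|^2$. The bound for the distance follows by applying $E$ to the straight segment from $(t,v)$ to $(t+j\ell,A^jv)$, which stays within distance $|v|$ of $\RR\times\{0\}$.
\end{proof}

For $r>0$ and $y\in X$, set
$$\Theta_r(y)=\sum_{g\in\Gamma}\exp\Bigl(-\frac{d(y,gy)^2}{2r^2}\Bigr).$$
This function is $\Gamma$-invariant, and will also be regarded as a function on $M$. It is a weighted count of geodesic loops. The next result bounds its integral over a small set, with no assumption on the injectivity radius.

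\begin{proposition}\label{upper}
Suppose that $0<r\le1/(100n)$, and let $U\subset M$ be a Borel set of diameter at most $r/100$. Then
$$\int_U\Theta_r\le2e^{\sqrt n/100}(2\pi r^2)^{n/2}.$$
\end{proposition}

\begin{proof}
Set $\delta=r/100$, $\eta=1/(100\sqrt n)$ and $s^2=(1+\eta)r^2$. We may assume that $U\ne\emptyset$. Choose $x\in X$ lying over a point of $U$, and a Borel subset $\widetilde U$ of the closed $\delta$-ball about $x$ which maps bijectively onto $U$. For $y\in\widetilde U$ and $g\in\Gamma$ we have
$$d(x,gy)^2\le(d(y,gy)+\delta)^2\le(1+\eta)\bigl(d(y,gy)^2+\delta^2/\eta\bigr).$$
Since $\delta^2/(2\eta r^2)=\sqrt n/200$, and since the sets $g\widetilde U$ are pairwise disjoint, it follows that
$$\int_U\Theta_r\le e^{\sqrt n/200}\int_X\exp\Bigl(-\frac{d(x,y)^2}{2s^2}\Bigr)\,dy.$$
As $K\ge-1$, the Jacobian of $\exp_x$ at $v$ is at most $(\sinh|v|/|v|)^{n-1}\le e^{n|v|^2/6}$. The last integral is therefore at most
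$$(2\pi s^2)^{n/2}(1-ns^2/3)^{-n/2}.$$
To finish, observe that $(1+\eta)^{n/2}\le e^{\sqrt n/200}$, and that $(1-ns^2/3)^{-n/2}\le2$ because $ns^2/3\le10^{-4}/n$.
\end{proof}

The following estimate takes the place of the pigeonhole principle. Note that $\det(I-zA)>0$ whenever $A$ is orthogonal and $0\le z<1$.

\begin{proposition}\label{powers}
Let $A\in O(m)$, let $\frac12\le z<1$, and let $J$ be an integer with $J\ge16m^{3/2}\log\frac1{1-z}$. Then
$$\sum_{0<|j|<J}\frac1{\det(I-zA^j)}\ge\frac{J}{4m}\,e^{\sqrt m/8}.$$
\end{proposition}

\begin{proof}
For a function $f$ on $\ZZ$, define its Fej\'er mean by
$$\langle f\rangle=\frac1{J^2}\sum_{p,q=1}^Jf(p-q)=\frac1J\sum_{|j|<J}\Bigl(1-\frac{|j|}J\Bigr)f(j).$$
Let $\langle f\rangle'=\langle f\rangle-f(0)/J$ be the same sum with the term $j=0$ removed.

Let $\mathcal P$ be the set of functions $j\mapsto\sum_\nu b_\nu\lambda_\nu^j$, where $|\lambda_\nu|=1$, $b_\nu\ge0$ and $\sum b_\nu<\infty$. It is closed under sums and products. If $|\lambda|=1$, the Fej\'er mean of $j\mapsto\lambda^j$ is $|J^{-1}\sum_{p=1}^J\lambda^p|^2$. Hence $\langle f\rangle\ge0$ for every $f\in\mathcal P$.

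Define real-valued functions on $\ZZ$ by
$$S(j)=\tr A^j,\qquad w(j)=\bigl(\sqrt m+S(j)\bigr)^2,$$
$$F(j)=-\log\det(I-zA^j)=\sum_{i\ge1}\frac{z^i}{i}S(ij).$$
The functions $S$, $w$ and $F-zS$ belong to $\mathcal P$. If $\lambda_1,\dots,\lambda_m$ are the eigenvalues of $A$, then $S(j)^2=|S(j)|^2=\sum_{p,q}(\lambda_p\overline{\lambda_q})^j$. Thus $S^2-m\in\mathcal P$, and so $\langle S^2\rangle\ge m$. Expanding $w$, we obtain
\begin{equation}\label{mass}
2m\le\langle w\rangle\le2\sqrt m\,\langle S\rangle+2\langle S^2\rangle.
\end{equation}
Since $w(F-zS)$ and $S^3$ belong to $\mathcal P$, and $z\ge\frac12$, we also have
\begin{equation}\label{bias}
\langle wF\rangle\ge\tfrac12\langle wS\rangle\ge\tfrac12\bigl(m\langle S\rangle+2\sqrt m\,\langle S^2\rangle\bigr)\ge\frac{\sqrt m}4\langle w\rangle.
\end{equation}

We now remove the term $j=0$. We have $0\le w\le4m^2$ and $F(0)=m\log\frac1{1-z}$. The hypothesis on $J$ and (\ref{mass}) give
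$$\frac{w(0)F(0)}J\le\frac{m^{3/2}}4\le\frac{\sqrt m}8\langle w\rangle
\qquad\text{and}\qquad\frac{w(0)}J\le m.$$
With (\ref{mass}) and (\ref{bias}), this shows that
$$\langle w\rangle'\ge m\qquad\text{and}\qquad\langle wF\rangle'\ge\frac{\sqrt m}8\langle w\rangle\ge\frac{\sqrt m}8\langle w\rangle'.$$
By Jensen's inequality,
$$4m^2\langle e^F\rangle'\ge\langle we^F\rangle'\ge\langle w\rangle'\exp\Bigl(\frac{\langle wF\rangle'}{\langle w\rangle'}\Bigr)\ge m\,e^{\sqrt m/8}.$$
The sum in the statement is at least $J\langle e^F\rangle'$, and the proposition follows.
\end{proof}

\section{Proof of the main theorem}\label{proof section}

In this section $M=X/\Gamma$ is negatively curved of dimension $n\ge10^6$. We set $m=n-1$ and
$$r=\frac1{100\,n}.$$
The first step is to estimate the contribution of one short geodesic to $\int\Theta_r$.

\begin{lemma}\label{lower}
Let $(L,\gamma)$ represent a closed geodesic of length $\ell\le\epsilon_n$, and let $T$ be the closed $1$-neighborhood of $L$ in $X$. Then
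$$\sum_{j\ne0}\int_{T/\langle\gamma\rangle}\exp\Bigl(-\frac{d(y,\gamma^jy)^2}{2r^2}\Bigr)\,dy\ \ge\ \frac{e^{\sqrt n/10}}{25\,n}\,(2\pi r^2)^{n/2}.$$
\end{lemma}

\begin{proof}
Let $I_j$ denote the $j$-th integral, and let $E$ and $A$ be as in Section \ref{prelim}. Define $\tau>0$ by $\tau^2=6nr^2$, so that $\tau=\sqrt6/(100\sqrt n)$. For each $j$, set
$$Q_j(v)=|A^jv-v|^2+\tau^2|v|^2,\qquad V_j=\{v\in\RR^m:Q_j(v)\le2nr^2\}.$$
On $V_j$ we have $|v|^2\le\frac13$. Hence $E$ maps $[0,\ell)\times V_j$ into $T$, and the image projects injectively to $T/\langle\gamma\rangle$.

On $V_j$ we also have $|A^jv-v|^2\le2nr^2$. For $v\in V_j$ and $y=E(t,v)$, Proposition \ref{normal} therefore gives
$$\frac{d(y,\gamma^jy)^2}{2r^2}\le\frac{j^2\ell^2}{r^2}+\frac{|A^jv-v|^2}{2r^2}+2n|v|^2,$$
and shows that the Jacobian of $E$ is at least $e^{-n|v|^2}$. As $\tau^2/(2r^2)=3n$, it follows that
$$I_j\ge\ell\,e^{-j^2\ell^2/r^2}\int_{V_j}e^{-Q_j(v)/2r^2}\,dv.$$
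For the Gaussian probability measure on $\RR^m$ with density proportional to $e^{-Q_j/2r^2}$, the mean of $Q_j$ is $mr^2$. By Markov's inequality, $V_j$ has measure at least $\frac12$. Writing $\det Q_j$ for the determinant of the quadratic form $Q_j$, we deduce that
\begin{equation}\label{gauss}
I_j\ge\frac\ell2\,e^{-j^2\ell^2/r^2}(2\pi r^2)^{m/2}(\det Q_j)^{-1/2}.
\end{equation}

Define $z\in(0,1)$ by $z^{-1/2}-z^{1/2}=\tau$. For $|\lambda|=1$ we have $|\lambda-1|^2+\tau^2=|1-z\lambda|^2/z$. Taking the product over the eigenvalues of $A^j$, we find that
$$(\det Q_j)^{-1/2}=\frac{z^{m/2}}{\det(I-zA^j)}.$$
The definition of $z$ says that $\sinh(\frac12\log\frac1z)=\tau/2$, so that $z\ge e^{-\tau}$. In particular
\begin{equation}\label{zbounds}
z\ge\tfrac12,\qquad z^{m/2}\ge e^{-n\tau/2}\ge e^{-\sqrt n/80},\qquad1-z=\tau\sqrt z\ge\frac1n.
\end{equation}

Now take
$$J=\Bigl\lfloor\frac{n^{1/4}r}{10\,\ell}\Bigr\rfloor.$$
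Since $\ell\le\epsilon_n$, the number inside the brackets is at least $100\,n^{3/2}\log n$. By (\ref{zbounds}), the hypotheses of Proposition \ref{powers} hold. Furthermore $J\ell\ge n^{1/4}r/20\ge r$, and $j^2\ell^2/r^2\le\sqrt n/100$ for $|j|<J$. Summing (\ref{gauss}) over $0<|j|<J$ and applying Proposition \ref{powers}, we obtain
\begin{align*}
\sum_{j\ne0}I_j&\ge\frac{J\ell}{8m}(2\pi r^2)^{m/2}\exp\Bigl(\frac{\sqrt m}8-\frac{\sqrt n}{80}-\frac{\sqrt n}{100}\Bigr)\\
&\ge\frac{(2\pi r^2)^{n/2}}{8\sqrt{2\pi}\,n}\exp\Bigl(\frac{\sqrt n}{10}-\frac18\Bigr),
\end{align*}
where we have used that $\sqrt m\ge\sqrt n-1$. Since $8\sqrt{2\pi}\,e^{1/8}<25$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $N\subset M$ be the closed $1$-neighborhood of $c_1\cup\dots\cup c_k$. For $a=1,\dots,k$, let $(L_a,\gamma_a)$ represent $c_a$, and let $T_a$ be the closed $1$-neighborhood of $L_a$. Define a $\langle\gamma_a\rangle$-invariant function on $X$ by
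$$f_a(y)=\mathbf 1_{T_a}(y)\sum_{j\ne0}\exp\Bigl(-\frac{d(y,\gamma_a^jy)^2}{2r^2}\Bigr),$$
and a $\Gamma$-invariant function by
$$f(y)=\sum_{a=1}^k\ \sum_{h\in\langle\gamma_a\rangle\backslash\Gamma}f_a(hy).$$
As a function on $M$, $f$ vanishes outside $N$. Since $d(hy,\gamma_a^jhy)=d(y,h^{-1}\gamma_a^jhy)$, Proposition \ref{distinct} shows that the terms making up $f(y)$ are distinct terms of the series $\Theta_r(y)$. Hence $f\le\Theta_r$. Unfolding the integral and applying Lemma \ref{lower}, we get
$$\int_N\Theta_r\ge\int_Mf=\sum_{a=1}^k\int_{X/\langle\gamma_a\rangle}f_a\ge\frac{k\,e^{\sqrt n/10}}{25\,n}(2\pi r^2)^{n/2}.$$

Choose a maximal subset of $N$ whose points have mutual distances at least $r/200=1/(20000\,n)$. Its cardinality $p$ is finite because $N$ is compact. By maximality, $N$ is covered by $p$ balls of radius $r/200$. Proposition \ref{upper} gives
$$\int_N\Theta_r\le2p\,e^{\sqrt n/100}(2\pi r^2)^{n/2}.$$
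Comparing the two estimates, we find that
$$p\ge\frac{k\,e^{9\sqrt n/100}}{50\,n}\ge k\,e^{\sqrt n/20},$$
since $e^{\sqrt n/25}\ge50n$ for $n\ge10^6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M=X/\Gamma$ be closed. There are two cases.

{\bf Case I: $M$ has a closed geodesic of length at most $\epsilon_n$.} By Theorem \ref{local}, $M$ contains at least $e^{\sqrt n/20}\ge2$ points whose mutual distances are at least $1/(20000\,n)>\epsilon_n$. This gives both assertions.

{\bf Case II: every closed geodesic in $M$ is longer than $\epsilon_n$.} Since $M$ is closed, every non-trivial $g\in\Gamma$ has an axis, on which its displacement is minimal. Thus $d(y,gy)>\epsilon_n$ for all $y\in X$. It follows that the covering map preserves distances on a closed ball $B\subset X$ of radius $\epsilon_n/4$. In particular $\diam M\ge\epsilon_n/2$.

By comparison of volumes, a Euclidean $n$-ball of radius $\epsilon_n/4$ contains at least $2^n$ points whose mutual distances are at least $\epsilon_n/8$. The exponential map at the center of $B$ does not decrease distances, so the same is true of $B$, and hence of $M$.
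\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
Suppose that $k$ distinct closed geodesics of length at most $\epsilon_n$ meet the ball $B(x,1)\subset M$. Set $\rho=1/(40000\,n)$. By Theorem \ref{local} there are points $x_1,\dots,x_k\in B(x,3)$ such that the open balls $B(x_a,\rho)$ are pairwise disjoint. For each $a$ we have $B(x_a,\rho)\subset B(x,4)\subset B(x_a,7)$.

Let $\omega_n$ be the volume of the Euclidean unit ball. A ball of radius $t$ in hyperbolic $n$-space has volume between $\omega_nt^n$ and $\omega_n\sinh^nt$. The Bishop--Gromov inequality therefore gives
$$\frac{\operatorname{vol}B(x_a,\rho)}{\operatorname{vol}B(x,4)}\ge\frac{\operatorname{vol}B(x_a,\rho)}{\operatorname{vol}B(x_a,7)}\ge\Bigl(\frac\rho{\sinh7}\Bigr)^n.$$
Summing over $a$, we conclude that $k\le(40000\,n\sinh7)^n\le(10^8n)^n$.
\end{proof}

\end{document}
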